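\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{que}[theo]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Equidistribution of all Hecke neighbours]{Equidistribution of all Hecke neighbours\\ and the mixed Littlewood conjecture}
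\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic probability measure of positive entropy for the geodesic flow on the modular surface. Aka and Gonen Cohen showed that its Hecke neighbours are uniformly tight, and that along a branch of a Hecke tree they equidistribute after a set of density zero is discarded. We prove that every sequence of Hecke neighbours whose degrees tend to infinity converges to the Haar measure. We also prove a conjecture of Einsiedler on irreducible quotients of $\SL_2(\R)\times\SL_2(\R)$, in a stronger form with no averaging. As an application, for all $\alpha$ outside a single set of Hausdorff dimension zero, the Lagrange constants of $n\alpha$ tend to zero and the mixed Littlewood conjecture holds for every pseudo-absolute value.

The proof combines a uniform estimate that keeps distinct Hecke neighbours apart with a rigidity theorem for families of measures that are equivariant along horocycles.
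\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is motivated by two questions about the integer multiples of a badly approximable number $\alpha$. By a \emph{pattern} we mean a non-empty finite word in the positive integers. We write $c(\beta)=\liminf_{q\to\infty}q\|q\beta\|$ for the Lagrange constant of $\beta$, where $\|\cdot\|$ is the distance to $\Z$.

\begin{que}[{Einsiedler, Fishman and Shapira \cite[Question~5.7]{EFS}}]
\label{que:EFS}
Does each pattern appear infinitely many times among the partial quotients of some multiple $n\alpha$?
\end{que}

\begin{que}[{Badziahin, Bugeaud, Einsiedler and Kleinbock \cite[Problem~3.2]{BBEK}}]
\label{que:BBEK}
Does $c(n\alpha)$ tend to zero as $n\to\infty$?
\end{que}

Aka and Gonen Cohen \cite{AGC} recently answered the first question when the continued fraction expansion of $\alpha$ has positive entropy. They can take $n=p^k$, for any prime $p$ and all large $k$ in a set of density one. Their result comes from the study of the Hecke neighbours of a measure invariant under the geodesic flow. The second question needs information on \emph{all} large $n$. We prove that the Hecke neighbours equidistribute with no exceptions, and thereby answer both questions, for all large $n$, under the same entropy assumption.

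\subsection{Hecke neighbours: equidistribution}

Let $G=\SL_2(\R)$, let $\Gamma<G$ be a lattice, and let $m_X$ be the Haar probability measure on $X=G/\Gamma$. The main example is $\Gamma=\SL_2(\Z)$. We use the matrices
\[
 a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
 u^+(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
 u^-(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},
\]
which form the groups $A$, $U^+$ and $U^-$, and we put $a=a_1$. An $a$-invariant probability measure has \emph{componentwise positive entropy} if almost all of its $a$-ergodic components have positive entropy. This holds for an $A$-invariant, $A$-ergodic measure $\mu$ with $h_\mu(a)>0$, because its $a$-ergodic components are $A$-translates of one another.

An element $r$ of the commensurator $\Comm_G(\Gamma)$ determines the group $\Gamma_r=\Gamma\cap r\Gamma r^{-1}$, the space $X_r=G/\Gamma_r$, and two finite coverings
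\[
 p_r,q_r:X_r\to X,\qquad p_r(g\Gamma_r)=g\Gamma,\quad q_r(g\Gamma_r)=gr\Gamma .
\]
Its \emph{degree} is $\deg r=[\Gamma:\Gamma_r]$. When $\Gamma=\SL_2(\Z)$ we have $r=n^{-1/2}M$, where $M$ is an integer matrix of determinant $n$ with coprime entries. The double coset $\Gamma r\Gamma$ then depends only on $n$, and $\deg r=n\prod_{p\mid n}(1+1/p)$.

A \emph{lift} of an $a$-invariant probability measure $\mu$ to $X_r$ is an $a$-invariant probability measure $\lambda$ with $(p_r)_*\lambda=\mu$. Following \cite{AGC}, we call $(q_r)_*\lambda$ a \emph{Hecke neighbour} of $\mu$. For $A$-invariant $\mu$, let $\mathcal T(\mu)$ be the set of Hecke neighbours that come from $A$-invariant lifts.

The two main theorems of \cite[\S1.1]{AGC} concern $\Gamma=\SL_2(\Z)$ and an $A$-ergodic $\mu$ of positive entropy. They say that $\mathcal T(\mu)$ is uniformly tight, and that almost all ergodic components of any measure in its closed convex hull have positive entropy. Our main theorem identifies the limits.

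\begin{theo}[Equidistribution of Hecke neighbours]
\label{theo:main}
Let $\Gamma<G$ be a lattice, and let $\mu$ be an $a$-invariant probability measure on $X$ with componentwise positive entropy. Let $r_n\in\Comm_G(\Gamma)$ satisfy $\deg r_n\to\infty$, and let $\lambda_n$ be any lift of $\mu$ to $X_{r_n}$. Then
\[
 (p_{r_n},q_{r_n})_*\lambda_n\longrightarrow\mu\times m_X
\]
weakly on $X\times X$. In particular $(q_{r_n})_*\lambda_n\to m_X$.
\end{theo}

For the lift that gives equal weight to all points of a fibre, this follows from the equidistribution of Hecke points (see \cite{EO}) and needs no entropy. A general lift, however, may select just one of the $\deg r$ points in each fibre. The entropy assumption cannot be dropped, since the neighbours of a closed geodesic can lose all their mass \cite[\S1.3]{AGC}. Both theorems of \cite{AGC} quoted above are contained in the following consequence.

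\begin{cor}
\label{cor:hull}
Let $\Gamma=\SL_2(\Z)$, and let $\mu$ be $A$-invariant and $A$-ergodic with $h_\mu(a)>0$. There are $A$-ergodic measures $\nu_1,\nu_2,\ldots\in\mathcal T(\mu)$, each of entropy $h_\mu(a)$, such that $\nu_i\to m_X$ and the closed convex hull of $\mathcal T(\mu)$ is the compact set
\[
 \Big\{c_0m_X+\sum_{i\geq1}c_i\nu_i\ :\ c_i\geq0,\ \sum_{i\geq0}c_i=1\Big\}.
\]
\end{cor}

\subsection{An arithmetic equidistribution theorem without averaging}

Johnson and Rudolph \cite{JR} considered an ergodic $\times p$-invariant measure of positive entropy on the circle. They showed that its images under $\times q^k$ tend on average to Lebesgue measure when $p$ and $q$ are multiplicatively independent. Einsiedler \cite[Conjecture~9.2]{E} conjectured the corresponding statement on irreducible quotients of $\SL_2(\R)\times\SL_2(\R)$, with the diagonal flows of the two factors in place of $\times p$ and $\times q$. A version with a $p$-adic second factor is proved in \cite[\S1.2]{AGC}, where a proof of the conjecture itself is announced. We show that the averaging is unnecessary, and that the translating elements need not lie in a diagonal group.

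Call $Y=(G\times L)/\Lambda$ an \emph{admissible quotient} if $L$ is a finite product of real and $p$-adic linear algebraic groups, $\Lambda$ is a lattice in $G\times L$, and $\Lambda\cap L$ is a finite normal subgroup of $L$. We allow $L$ to be trivial, so $X$ is admissible. The groups $G$ and $L$ act on $Y$ and the two actions commute. We write $\ell\to\infty$ when $\ell$ leaves every compact subset of $L$.

\begin{theo}
\label{theo:translates}
Let $Y=(G\times L)/\Lambda$ be an admissible quotient, and let $\sigma$ be an $a$-invariant probability measure on $Y$ with componentwise positive entropy.
\begin{enumerate}
\item The measures $\ell_*\sigma$, $\ell\in L$, are uniformly tight, and all their limits as $\ell\to\infty$ are $G$-invariant.
\item If $\Lambda$ projects densely to $L$, then $(\mathrm{id},\ell)_*\sigma\to\sigma\times m_Y$ as $\ell\to\infty$, where $m_Y$ is the Haar probability measure. In particular $\ell_*\sigma\to m_Y$.
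\end{enumerate}
\end{theo}

An irreducible lattice in $\SL_2(\R)\times\SL_2(\R)$ projects densely to the second factor and meets it in a central subgroup. So part (2) gives
\[
 (e,a_t)_*\sigma\longrightarrow m_Y\qquad(|t|\to\infty),
\]
and Einsiedler's conjecture follows by averaging over $t$.

For the $p$-adic version, let $Y_p=(\PGL_2(\R)\times\PGL_2(\Q_p))/\PGL_2(\Z[1/p])$, and let $\pi:Y_p\to X=G/\SL_2(\Z)$ be the quotient by $\PGL_2(\Z_p)$.

\begin{cor}
\label{cor:padic}
Let $\sigma$ be an $a$-invariant probability measure on $Y_p$ such that $\pi_*\sigma$ has componentwise positive entropy. Then $\pi_*(\ell_*\sigma)\to m_X$ as $\ell\to\infty$ in $\PGL_2(\Q_p)$.
\end{cor}

In \cite{AGC} this convergence is obtained for $\ell=\diag(p^k,1)$, with $k$ restricted to a set of density one.

\subsection{Continued fraction patterns}

Take $\Gamma=\SL_2(\Z)$. For irrational $\alpha$ let $x_\alpha=u^+(-\alpha)\Gamma$, and let $\Omega_\alpha\subset X$ be the set of limit points of $a_tx_\alpha$ as $t\to+\infty$. For badly approximable $\alpha$, let $h_{\rm cf}(\alpha)$ be the exponential growth rate in $n$ of the number of patterns of length $n$ in its expansion. By the variational principle, $h_{\rm cf}(\alpha)>0$ exactly when $\Omega_\alpha$ carries an $A$-invariant probability measure of positive entropy. The set
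\[
 \mathcal E=\{\alpha\text{ badly approximable}:h_{\rm cf}(\alpha)=0\}
\]
has Hausdorff dimension zero. For these two standard facts see \cite[\S\S1.3--1.4]{AGC} and \cite{MM}. Below, matrices act on real numbers by M\"obius transformations.

\begin{theo}
\label{theo:patterns}
Let $\alpha$ be an irrational number for which $\Omega_\alpha$ carries an $A$-invariant probability measure of positive entropy, for instance a badly approximable number outside $\mathcal E$. For every pattern $w$ there is $n_0$ such that $w$ appears infinitely often in the expansion of $n\alpha$ for every $n\geq n_0$.

More generally, $w$ appears infinitely often in the expansion of $M\cdot\alpha$ for every integer matrix $M$ with coprime entries and $|\det M|\geq n_0$.
\end{theo}

\subsection{Applications to the mixed Littlewood conjecture}

Given a sequence $\cD=(d_k)_{k\geq1}$ of integers $d_k\geq2$, put $e_0=1$, $e_k=d_1\cdots d_k$, and $|q|_\cD=\min\{1/e_k:e_k\mid q\}$. De Mathan and Teuli\'e \cite{dMT} conjectured that $\inf_{q\geq1}q|q|_\cD\|q\alpha\|=0$ for all $\alpha$ and $\cD$. Einsiedler and Kleinbock \cite{EK} showed that the exceptions have Hausdorff dimension zero when $\cD$ is constant. For $\cD$ constant and prime, \cite[Theorem~2.1]{BBEK} shows that they lie in $\mathcal E$, and \cite{AGC} gives another proof. These arguments use a rank-two group action, which a general $\cD$ does not provide. Theorem~\ref{theo:patterns} handles all sequences at once, bounded or not.

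\begin{cor}
\label{cor:littlewood}
For every real $\alpha\notin\mathcal E$ we have $\lim_{n\to\infty}c(n\alpha)=0$, and
\[
 \liminf_{q\to\infty}q\,|q|_\cD\,\|q\alpha\|=0\qquad\text{for every sequence }\cD .
\]
Thus the numbers that violate the mixed Littlewood conjecture for at least one $\cD$ form a set of Hausdorff dimension zero.
\end{cor}

It was known that $\inf_nc(n\alpha)=0$ for every $\alpha$ \cite[Theorem~1.11]{EFS}, and that $c(n\alpha)\to0$ when a tail of the expansion is a recurrent word \cite[Theorem~3.3]{BBEK}. Our method gives no rate of decay; see \cite[\S7.3]{BH} for an obstruction to one. It also says nothing about $\alpha\in\mathcal E$, so we do not settle Questions~\ref{que:EFS} and~\ref{que:BBEK} in full.

\subsection{Overview of the argument and organization of the paper}

The equidistribution theorem of \cite{AGC} uses Ces\`aro averaging to create a second invariance, after which Lindenstrauss's measure classification \cite{Li} applies. A limit along an arbitrary sequence has no evident second invariance, so we argue differently.

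As in \cite{AGC}, we couple $\mu$ with its neighbour. Disintegrating over the first coordinate gives probability measures $\eta^n_x$ on $X$, indexed by $x\in X$, which are equivariant under $a$, $U^+$ and $U^-$. This property passes to a limit family $\eta_x$. Two steps then show that $\eta_x=m_X$.

The first step shows that $\eta_x$ has no atoms, although each $\eta^n_x$ may be a point mass. For this we compare two different neighbours. The measures $\eta^n_x$ and $\eta^k_x$ live on disjoint Hecke orbits, so their product does not charge the diagonal. Proposition~\ref{prop:short} bounds the mass of a punctured neighbourhood of the diagonal, uniformly over all equivariant families. Letting $k\to\infty$ and then $n\to\infty$, we find that $\eta_x\times\eta_x$ does not charge the diagonal either. The idea of using horocyclic averages to push mass away from the eigendirections of $a$ comes from the treatment of the cusp in \cite[\S2.4]{AGC}. Applied near the diagonal, it plays the part that linearisation \cite{DM} plays for unipotent flows.

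The second step, Theorem~\ref{theo:rigidity}, shows that a non-atomic equivariant family consists of $G$-invariant measures. This statement is in the spirit of Benoist and Quint \cite{BQ}. Its proof uses Ratner's shearing argument \cite{Ra} in the manner of the low entropy method of \cite{Li}, from which we also take the device of moving along the geodesic to find a good scale; compare \cite{MO}. Our situation is simpler than that of \cite{Li}, because the two points being sheared lie over the same base point and so share their conditional measures.

Section~\ref{sec:families} carries out these steps for admissible quotients and proves Theorem~\ref{theo:main} and Corollary~\ref{cor:hull}. Section~\ref{sec:applications} proves the remaining results.

\section{Equivariant families and Hecke neighbours}
\label{sec:families}

\noindent In Sections~\ref{subsec:conditional}--\ref{subsec:separated} we fix an admissible quotient $Z$ and an $a$-invariant, $a$-ergodic probability measure $\mu$ on $Z$ with $h_\mu(a)>0$. We also fix an admissible quotient $Y=(G\times L)/\Lambda$, possibly equal to $Z$. A \emph{$G$-space} is a second countable locally compact space with a continuous $G$-action, and $G$ acts diagonally on products.

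We abbreviate $U=U^+$ and $u=u^+$. Conjugation by the Weyl element exchanges $(a,U^+)$ and $(a^{-1},U^-)$, so everything we do for the first pair has a counterpart for the second.

\subsection{Conditional measures along horocycles}
\label{subsec:conditional}

The group $U$ is the full expanding horospherical subgroup of $a$. We use the following standard consequence.

\begin{prop}[{\cite[\S9]{MT}, \cite[\S7]{EL}}]
\label{prop:subordinate}
There is a countably generated $\sigma$-algebra $\cA$ of Borel subsets of $Z$ such that $a\cA\subset\cA$, the atom of almost every $z$ is contained in $u([-\rho,\rho])z$ for some $\rho=\rho(z)$, and $H_\mu(a^{-1}\cA\mid\cA)=h_\mu(a)$.
\end{prop}

Let $[z]_n$ be the atom of $z$ in $\cA_n=a^n\cA$; these atoms increase with $n$. Choose conditional measures $\mu^0_z$ for $\cA$ that are constant on atoms. Then $\mu^n_z=a^n_*\mu^0_{a^{-n}z}$ are conditional measures for $\cA_n$. With $I(z)=-\log\mu^0_z([z]_{-1})$ we have, almost everywhere,
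\[
 -\log\mu^0_z([z]_{-n})=\sum_{k=0}^{n-1}I(a^kz)\longrightarrow\infty,
\]
since $\int I\,d\mu=h_\mu(a)>0$. So $\mu^0_z(\{z\})=0$ for almost every $z$, and hence almost every $\mu^0_z$ is non-atomic.

If a non-trivial element of $U$ fixes $z$, then $a^{-n}z$ leaves every compact set. By Poincar\'e recurrence such points form a null set. There is therefore an $a$-invariant conull Borel set $Z_*$ such that, for $z\in Z_*$ and all $n$, the map $s\mapsto u(s)z$ is injective and
\[
 \mu^n_z=\int\delta_{u(s)z}\,d\kappa^n_z(s)
\]
for a unique non-atomic probability measure $\kappa^n_z$ on $\R$. By construction,
\begin{equation}
\label{eq:scaling}
 \kappa^n_z\text{ is the image of }\kappa^0_{a^{-n}z}\text{ under }t\mapsto e^{2n}t .
\end{equation}
We write $\kappa^+_z=\kappa^0_z$, and $\kappa^-_z$ for its counterpart for $(a^{-1},U^-)$.

\subsection{Equivariant families and averaging}

\begin{defn}
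An \emph{equivariant family} on a $G$-space $W$ is a Borel map $z\mapsto\eta_z$ from $Z$ to the probability measures on $W$, for which there is a conull set $Z'\subset Z$ with
\[
 \eta_{gz}=g_*\eta_z\qquad\text{whenever }g\in\{a\}\cup U^+\cup U^-\text{ and }z,gz\in Z'.
\]
We associate to it the $a$-invariant measures $J_\eta=\int\delta_z\times\eta_z\,d\mu(z)$ on $Z\times W$ and $\bar\eta=\int\eta_z\,d\mu(z)$ on $W$.
\end{defn}

In smooth dynamics this condition is known as invariance under stable and unstable holonomies; see \cite{AV}. Convex combinations of equivariant families are equivariant, and so are products $z\mapsto\eta_z\times\eta'_z$. We write $\eta^n\to\eta$ if, for each $f\in C_c(W)$, the functions $z\mapsto\eta^n_z(f)$ converge weakly in $L^2(\mu)$ to $z\mapsto\eta_z(f)$. This implies $J_{\eta^n}\to J_\eta$.

\begin{lem}
\label{lem:limits}
Let $\eta^n$ be equivariant families on $W$ such that the measures $\bar\eta^n$ are uniformly tight. Then a subsequence converges to an equivariant family.
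\end{lem}

\begin{proof}
Let $(f_i)$ be dense in the unit ball of $C_c(W)$. The maps $z\mapsto(2^{-i}\eta^n_z(f_i))_i$ are bounded in the Hilbert space $L^2(\mu;\ell^2)$, so we may assume that they converge weakly. By Mazur's lemma, finite convex combinations of them converge in norm to the same limit, and along a subsequence they converge almost everywhere. So there are equivariant families $\tilde\eta^k$ such that $\tilde\eta^k_z$ converges weak-$*$ to a measure $\eta_z$ for almost every $z$, and $z\mapsto\eta_z(f)$ is the weak limit of $z\mapsto\eta^n_z(f)$ for each $f\in C_c(W)$. The equivariance relations pass to this pointwise limit, on the intersection of countably many conull sets. Finally $\eta_z(W)\leq1$, and tightness gives $\int\eta_z(W)\,d\mu=1$.
\end{proof}

For $\xi=(z,w)\in Z_*\times W$ and $n\geq0$, define a probability measure on $Z\times W$ by
\begin{equation}
\label{eq:theta}
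 \Theta^n_\xi=\int\delta_{(u(s)z,\,u(s)w)}\,d\kappa^n_z(s).
\end{equation}
For $\xi'=(z',w')\in Z_*\times W$, write $\xi\sim_n\xi'$ if $\xi'\in U\xi$ and $z'\in[z]_n$. These equivalence relations increase with $n$. Hence the $\sigma$-algebras $\cB_n$ of Borel subsets of $Z_*\times W$ that are unions of $\sim_n$-classes decrease. If $\xi'=u(t)\xi\sim_n\xi$, then $\mu^n_{z'}=\mu^n_z$, so $\kappa^n_{z'}$ is the translate of $\kappa^n_z$ by $-t$. Thus
\begin{equation}
\label{eq:constant}
 \xi\sim_n\xi'\quad\Longrightarrow\quad\Theta^k_\xi=\Theta^k_{\xi'}\ \text{ for all }k\geq n .
\end{equation}

\begin{lem}
\label{lem:averaging}
Let $\eta$ be an equivariant family on $W$ and $J=J_\eta$. For $J$-almost every $\xi$, the measure $\Theta^n_\xi$ is carried by the $\sim_n$-class of $\xi$. For every bounded Borel function $F$ we have $\Theta^n_\xi(F)=\mathbb E_J(F\mid\cB_n)(\xi)$ almost everywhere. In particular $\int\Theta^n_\xi\,dJ(\xi)=J$.
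\end{lem}

\begin{proof}
For almost every $z$ and $\kappa^n_z$-almost every $s$, both $z$ and $u(s)z$ lie in $Z'\cap Z_*\cap[z]_n$. This gives the first assertion. Put $\bar F(z)=\int F(z,w)\,d\eta_z(w)$. By equivariance,
\[
 \int\Theta^n_\xi(F)\,dJ(\xi)=\iint\bar F(u(s)z)\,d\kappa^n_z(s)\,d\mu(z)=\int\mu^n_z(\bar F)\,d\mu(z)=\int F\,dJ .
\]
For $B\in\cB_n$ we have $\Theta^n_\xi(1_BF)=1_B(\xi)\Theta^n_\xi(F)$ almost everywhere. Applying the last display to $1_BF$ gives $\int_B\Theta^n_\xi(F)\,dJ=\int_BF\,dJ$. By \eqref{eq:constant}, the function $\xi\mapsto\Theta^n_\xi(F)$ is $\cB_n$-measurable.
\end{proof}

\subsection{Short vectors and tightness}

We write elements of $\fg=\mathfrak{sl}_2(\R)$ as
\[
 v=(v_0,v_+,v_-)=\begin{pmatrix}v_0&v_+\\v_-&-v_0\end{pmatrix},
\]
and put $|v|=\max(|v_0|,|v_+|,|v_-|)$ and $\fg_\delta=\{v:|v|<\delta\}$. In these coordinates
\begin{equation}
\label{eq:adjoint}
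\begin{aligned}
 \Ad(a^k)v&=(v_0,\ e^{2k}v_+,\ e^{-2k}v_-),\\
 \Ad(u(s))v&=(v_0+sv_-,\ v_+-2sv_0-s^2v_-,\ v_-).
\end{aligned}
\end{equation}
We will twice use the following fact, which is proved by passing to a finite subcover.
\begin{itemize}
\item[$(*)$] If lower semicontinuous functions on a compact space increase pointwise to a limit that is everywhere greater than $1/2$, then one of them is everywhere greater than $1/2$.
\end{itemize}

The next proposition controls both the cusp of $Y$ and the diagonal in $Y\times Y$. It is essential that $\delta$ does not depend on the family.

\begin{prop}
\label{prop:short}
Let $W$ be a $G$-space, and let $S$ be a closed $G$-invariant subset of $W\times(\fg\setminus\{0\})$, with fibres $S(w)$. Let $Q\subset W$ be closed. Suppose that for every compact $B\subset G$ there is $\delta_0>0$ such that, for each $w\in BQ$, the set $S(w)\cap\fg_{\delta_0}$ is contained in a line through $0$. Then for every $\eps>0$ there is $\delta>0$ such that every equivariant family $\eta$ on $W$ satisfies
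\[
 \bar\eta\big(\{w\in Q:S(w)\cap\fg_\delta\neq\varnothing\}\big)\leq\eps .
\]
\end{prop}

\begin{proof}
For $0<\theta<1$, call $v$ \emph{$\theta$-mixed} if at least two of its coordinates exceed $\theta|v|$ in absolute value. This condition is open and invariant under scaling. We first use horocyclic averages to make short vectors mixed, and then use $a$-invariance to show that short mixed vectors are rare.

Let $v\neq0$. For at least one choice of sign, $\Ad(u^\pm(s))v$ has at least two non-zero coordinates for all but finitely many $s$. Indeed, if $(v_0,v_-)\neq(0,0)$ this holds for $u^+$ by \eqref{eq:adjoint}, and otherwise $\Ad(u^-(s))v=(-sv_+,v_+,-s^2v_+)$. Define
\[
 \varphi_\theta(z,v)=\sum_\pm\kappa^\pm_z\big(\{s:|s|<1/\theta,\ \Ad(u^\pm(s))v\text{ is $\theta$-mixed}\}\big).
\]
This is lower semicontinuous in $v$ by Fatou's lemma. When $\kappa^+_z$ and $\kappa^-_z$ are non-atomic, it increases as $\theta\downarrow0$ to a limit that is at least $1$. By $(*)$ on the unit sphere, we can fix $\theta$ and a Borel set $D\subset Z$ with $\mu(D)>1-\eps/2$ such that $\varphi_\theta(z,v)>1/2$ for all $z\in D$ and $v\neq0$.

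Let $B=\{u^\pm(s):|s|\leq1/\theta\}$, let $\delta_0$ be given by the hypothesis, and let $R$ bound the operator norm of $\Ad(g)$ for $g\in B$. Put $M=3(1+\log(1/\theta))$. Choose an integer $T\geq8M/\eps$, and then $\delta>0$ with $e^{2T}R\delta<\delta_0$. Consider the sets
\begin{align*}
 F&=\{w\in Q:S(w)\cap\fg_\delta\neq\varnothing\},\\
 F'&=\{w\in BQ:S(w)\cap\fg_{R\delta}\text{ contains a $\theta$-mixed vector}\}.
\end{align*}
For $(z,w)\in D\times F$, the invariance of $S$ gives
\[
 \sum_\pm\kappa^\pm_z\big(\{s:u^\pm(s)w\in F'\}\big)>\tfrac12 .
\]
By Lemma~\ref{lem:averaging} and its counterpart for $U^-$, the integral of the left side over $Z\times W$ against $J_\eta$ is $2\bar\eta(F')$. Therefore
\begin{equation}
\label{eq:FF}
 \bar\eta(F)\leq J_\eta(D\times F)+\eps/2\leq4\bar\eta(F')+\eps/2 .
\end{equation}

For any $v\neq0$, at most $M$ of the vectors $\Ad(a^k)v$, $k\in\Z$, are $\theta$-mixed. To see this, note that the absolute ratio of two given non-zero coordinates is a geometric progression in $k$ with ratio $e^{\pm2}$ or $e^{\pm4}$. It lies in $(\theta,1/\theta)$ at most $1+\log(1/\theta)$ times.

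Now suppose that $a^kw$ and $a^{k'}w$ lie in $F'$, where $0\leq k,k'<T$, and let $v$ and $v'$ be corresponding mixed vectors. Both $\Ad(a^{k'-k})v$ and $v'$ lie in $S(a^{k'}w)\cap\fg_{\delta_0}$, so they are proportional. Hence $\Ad(a^{k'-k})v$ is $\theta$-mixed. It follows that every orbit segment of length $T$ visits $F'$ at most $M$ times. Since $\bar\eta$ is $a$-invariant, $\bar\eta(F')\leq M/T\leq\eps/8$, and \eqref{eq:FF} completes the proof.
\end{proof}

As a first application, we extend the tightness theorem of \cite{AGC} to admissible quotients.

\begin{prop}
\label{prop:tight}
The measures $\bar\eta$, where $\eta$ ranges over all equivariant families on $Y$, are uniformly tight.
\end{prop}

\begin{proof}
Write $L=L_\infty\times L_f$, with $L_\infty$ real and $L_f$ totally disconnected. By Zassenhaus's lemma \cite[Theorem~8.16]{Rag}, the Lie group $G\times L_\infty$ has an identity neighbourhood whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Choose $\delta_0>0$ and a compact identity neighbourhood $C_\infty\subset L_\infty$ such that $\exp(\fg_{\delta_0})\times C_\infty$ lies in that neighbourhood. Let $C=C_\infty\times C_f$, where $C_f<L_f$ is a compact open subgroup. Shrinking $C$, we may assume that it meets the finite group $\Lambda\cap L$ trivially. Put
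\[
 S(y)=\{v\neq0:y\in\exp(v)Cy\}.
\]
This defines a closed subset of $Y\times(\fg\setminus\{0\})$, which is $G$-invariant because $G$ commutes with $C$.

The stabiliser of $y$ in $G\times L_\infty\times C_f$ projects to a discrete subgroup of $G\times L_\infty$. So if $v,v'\in S(y)\cap\fg_{\delta_0}$, then $\exp v$ and $\exp v'$ lie in a connected nilpotent Lie subgroup of $\SL_2(\R)$, and hence commute. For $\delta_0$ small this forces $[v,v']=0$, so $v$ and $v'$ are proportional. Proposition~\ref{prop:short} therefore applies with $Q=W=Y$.

The stabiliser in $L$ of every point of $Y$ is $\Lambda\cap L$. Thus, if $S(y)\cap\fg_\delta=\varnothing$, the stabiliser of $y$ in $G\times L$ meets the identity neighbourhood $\exp(\fg_\delta)\times C$ trivially. Since $Y$ has finite volume, such points $y$ form a relatively compact set \cite[Theorem~1.12]{Rag}.
\end{proof}

\subsection{Rigidity of equivariant families}

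\begin{theo}
\label{theo:rigidity}
Let $\eta$ be an equivariant family on $Y$ such that, for almost every $z$, the measure $\eta_z$ gives zero mass to each $L$-orbit. Then $\eta_z$ is $G$-invariant for almost every $z$.
\end{theo}

\begin{proof}
Let $J=J_\eta$, and let $\tau_c(z,y)=(z,u(c)y)$ be the horocycle flow in the second coordinate alone. We show that $J$ is invariant under every $\tau_c$. This means that almost every $\eta_z$ is $U^+$-invariant. The symmetric argument gives $U^-$-invariance, and these two groups generate $G$.

\smallskip
\emph{Step 1: almost every $\eta_z$ gives zero mass to each $UL$-orbit.}
The measure $\nu=\int\eta_z\times\eta_z\,d\mu$ on $Y\times Y$ is $a$-invariant, and $\nu(\{y'\in Ly\})=0$. If $y'=u(s)\ell y$ with $\ell\in L$, then $a^{-k}y'=u(e^{-2k}s)\ell a^{-k}y$. If the pair $(y,y')$ is also recurrent under $a^{-1}$, this gives $y'=\ell y$ in the limit. By Poincar\'e recurrence, $\nu(\{y'\in ULy\})=0$, which proves the claim.

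\smallskip
\emph{Step 2: limits of horocyclic averages.}
Apply Lemma~\ref{lem:averaging} and the reverse martingale theorem to a countable dense subset of $C_c(Z\times Y)$. For $J$-almost every $\xi$, the measures $\Theta^n_\xi$ converge weak-$*$ to a limit $\Theta_\xi$, and
\begin{equation}
\label{eq:decomposition}
 J=\int\Theta_\xi\,dJ(\xi).
\end{equation}
In particular, the Borel set $\Xi\subset Z_*\times Y$ on which the limit exists and has mass one is conull. From \eqref{eq:scaling} and \eqref{eq:theta} we get $\Theta^{n+1}_{a\xi}=a_*\Theta^n_\xi$ and $\Theta^n_{\tau_c\xi}=(\tau_c)_*\Theta^n_\xi$. Together with \eqref{eq:constant}, this shows that $\Xi$ is invariant under $a$, $\tau_c$ and $\sim_n$, and that everywhere on $\Xi$
\begin{equation}
\label{eq:properties}
 \Theta_{a\xi}=a_*\Theta_\xi,\qquad\Theta_{\tau_c\xi}=(\tau_c)_*\Theta_\xi,\qquad\Theta_{\xi'}=\Theta_\xi\ \text{ if }\xi'\sim_n\xi .
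\end{equation}

Let $H_\xi=\{c:(\tau_c)_*\Theta_\xi=\Theta_\xi\}$, a closed subgroup of $\R$. We have $H_{a\xi}=e^2H_\xi$. By Poincar\'e recurrence, $\inf(H_\xi\cap(0,\infty))$ is $0$ or $\infty$ almost everywhere, so $H_\xi$ is $\R$ or $\{0\}$. In view of \eqref{eq:decomposition}, it remains to show that
\[
 \Xi_0=\{\xi\in\Xi:H_\xi=\{0\}\}
\]
is null. Suppose that it is not, and let $J_0$ be the normalised restriction of $J$ to $\Xi_0$. The set $\Xi_0$ is $a$-invariant and belongs to every $\cB_n$. Hence $J_0$ is $a$-invariant, and $\Theta^n_\xi(F)=\mathbb E_{J_0}(F\mid\cB_n)(\xi)$ for $J_0$-almost every $\xi$.

\smallskip
\emph{Step 3: good sets.}
Put $\eps=1/100$. By Lusin's theorem there is a compact $K\subset\Xi_0$ with $J_0(K)>1-\eps$ on which $\xi\mapsto\Theta_\xi$ is continuous. Let $\mathcal P$ be the compact set of polynomials $c_1t+c_2t^2$ with $e^{-4}\leq\max(|c_1|,|c_2|)\leq2$. Since $\kappa^0_z$ is non-atomic, $(*)$ provides $\rho>1$ and a Borel set $D\subset Z_*$ with $J_0(D\times Y)>1-\eps$ such that
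\begin{equation}
\label{eq:polynomial}
 \kappa^0_z\big(\{t:|t|<\rho,\ |P(t)|>1/\rho\}\big)>\tfrac12\qquad(z\in D,\ P\in\mathcal P).
\end{equation}
Let $K_1$ be the set of $\xi\in K\cap(D\times Y)$ such that, for every $n\geq0$, the measure $\Theta^n_\xi$ is carried by the $\sim_n$-class of $\xi$ and $\Theta^n_\xi(K)\geq3/4$. Doob's maximal inequality gives $J_0(K_1)\geq1-6\eps$. Let $K_2$ be the set of $\xi$ such that
\begin{equation}
\label{eq:maximal}
 \#\{0\leq j<T:a^{-j}\xi\notin K_1\}\leq T/10\qquad\text{for all integers }T\geq1 .
\end{equation}
The maximal ergodic theorem gives $J_0(K_2)\geq1-60\eps>0$, so $J(K_2)>0$.

Choose $z$ satisfying Step 1 such that the fibre $\{y:(z,y)\in K_2\}$ has positive $\eta_z$-measure. Choose $y$ in this fibre and in the support of the restriction of $\eta_z$ to it. The fibre then contains points $y'\notin ULy$ arbitrarily close to $y$. We obtain points $\xi=(z,y)$ and $\xi'=(z,y')$ of $K_2$ with
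\[
 y'=\exp(v)\ell y,\qquad(v_0,v_-)\neq(0,0),
\]
where $(v,\ell)$ runs through a sequence in $\fg\times L$ tending to $(0,e)$. All limits below are taken along this sequence.

\smallskip
\emph{Step 4: choice of scale.}
For an integer $j\geq0$, let $n(j)$ be the largest integer $n$ such that
\begin{equation}
\label{eq:scale}
 e^{2n}|v_0|\leq1\qquad\text{and}\qquad e^{4n+2j}|v_-|\leq1 .
\end{equation}
Put $N=n(0)$. Then $N\to\infty$, and we assume $N\geq1$. The function $n(j)$ is non-increasing, and $n(j+2)\geq n(j)-1$. So for $0\leq j<N$ we have
\[
 N/2\leq n(j)\leq N,\qquad0\leq j+n(j)<2N .
\]
Moreover, $j\mapsto j+n(j)$ is strictly increasing on each parity class, so it is at most two-to-one. By \eqref{eq:maximal}, the number of $j\in[0,N)$ for which one of the three points
\[
 a^{-j}\xi,\qquad a^{-j}\xi',\qquad a^{-j-n(j)}\xi
\]
lies outside $K_1$ is at most $\frac N{10}+\frac N{10}+2\cdot\frac{2N}{10}<N$. Fix $j\in[0,N)$ for which all three lie in $K_1$, and put $n=n(j)$, $\zeta=a^{-j}\xi$ and $\zeta'=a^{-j}\xi'$. Note that $n\to\infty$ and $a^{-j-n}z\in D$.

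\smallskip
\emph{Step 5: shearing.}
By \eqref{eq:scale} and the maximality of $n$, the polynomial
\[
 P(t)=2e^{2n}v_0\,t+e^{4n+2j}v_-\,t^2
\]
belongs to $\mathcal P$. The points $\zeta$ and $\zeta'$ have the same first coordinate $a^{-j}z$. By \eqref{eq:scaling}, $\Theta^n_\zeta$ and $\Theta^n_{\zeta'}$ are the laws of $u(e^{2n}t)\zeta$ and $u(e^{2n}t)\zeta'$ when $t$ has law $\kappa^0_{a^{-j-n}z}$. Each of these two points lies outside $K$ with probability at most $1/4$. By \eqref{eq:polynomial} we can therefore find $t$ with $|t|<\rho$ and $|P(t)|>1/\rho$ such that, with $s=e^{2n}t$,
\[
 u(s)\zeta\in K,\qquad u(s)\zeta'\in K,\qquad u(s)\zeta\sim_n\zeta,\qquad u(s)\zeta'\sim_n\zeta' .
\]

By \eqref{eq:adjoint}, the second coordinates of $\zeta$ and $\zeta'$ differ by $\exp(v')\ell$, and those of $u(s)\zeta$ and $u(s)\zeta'$ differ by $\exp(v'')\ell$, where
\begin{align*}
 v'&=(v_0,\ e^{-2j}v_+,\ e^{2j}v_-),\\
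 v''&=(v_0+se^{2j}v_-,\ e^{-2j}v_+-P(t),\ e^{2j}v_-).
\end{align*}
By \eqref{eq:scale}, $|e^{2j}v_-|\leq e^{-4n}$ and $|se^{2j}v_-|\leq\rho e^{-2n}$. Hence $v'\to0$ and $v''+(0,P(t),0)\to0$, while $1/\rho<|P(t)|\leq4\rho^2$.

Pass to a subsequence along which $\zeta\to\zeta_1\in K$, $u(s)\zeta\to\zeta_2\in K$ and $-P(t)\to c\neq0$. Then $\zeta'\to\zeta_1$ and $u(s)\zeta'\to\tau_c\zeta_2$, so $\tau_c\zeta_2\in K$. Continuity on $K$ and \eqref{eq:properties} give
\[
 (\tau_c)_*\Theta_{\zeta_2}=\Theta_{\tau_c\zeta_2}=\lim\Theta_{u(s)\zeta'}=\lim\Theta_{\zeta'}=\Theta_{\zeta_1}=\lim\Theta_\zeta=\lim\Theta_{u(s)\zeta}=\Theta_{\zeta_2}.
\]
Thus $c\in H_{\zeta_2}$, which contradicts $\zeta_2\in\Xi_0$.
\end{proof}

\subsection{Limits of separated families}
\label{subsec:separated}

Call a sequence $(\eta^n)$ of equivariant families on $Y$ \emph{separated} if, for every $n$ and every compact $C\subset L$, all sufficiently large $k$ satisfy
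\[
 (\eta^n_z\times\eta^k_z)\big(\{(y,y'):y'\in Cy\}\big)=0\qquad\text{for almost every }z .
\]

\begin{theo}
\label{theo:separated}
Let $(\eta^n)$ be a separated sequence of equivariant families on $Y$. Then every subsequence has a further subsequence that converges to a family of $G$-invariant probability measures. If $m_Y$ is the only $G$-invariant probability measure on $Y$, then $J_{\eta^n}\to\mu\times m_Y$.
\end{theo}

\begin{proof}
Subsequences of a separated sequence are separated. By Proposition~\ref{prop:tight} and Lemma~\ref{lem:limits}, we may assume that $\eta^n\to\eta$ for an equivariant family $\eta$. Put $\nu=\int\eta_z\times\eta_z\,d\mu$. We show that
\begin{equation}
\label{eq:diffuse}
 \nu\big(\{(y,y'):y'\in Ly\}\big)=0 .
\end{equation}
Then almost every $\eta_z$ gives zero mass to each $L$-orbit, and Theorem~\ref{theo:rigidity} yields both assertions.

Fix compact sets $Q\subset Y$ and $C\subset L$. On $W=Y\times Y$ consider the closed $G$-invariant set with fibres
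\[
 S(y,y')=\{v\neq0:y'\in\exp(v)Cy\}.
\]
We claim that for each compact $B\subset G$ there is $\delta_0>0$ such that $S(y,y')\cap\fg_{\delta_0}$ has at most one element when $y\in BQ$. Otherwise there are $y_i\in BQ$, vectors $v_i\neq v_i'$ tending to $0$, and $\ell_i\in C^{-1}C$ such that $(\exp(-v_i')\exp(v_i),\ell_i)$ fixes $y_i$. We may assume that $y_i\to y$ and $\ell_i\to\ell$. Then $\ell y=y$, so $\ell$ lies in $\Lambda\cap L$ and acts trivially on $Y$. The elements $(\exp(-v_i')\exp(v_i),\ell_i\ell^{-1})$ therefore fix $y_i$ and tend to the identity. Since the $y_i$ stay in a compact set, these elements are eventually trivial, which contradicts $v_i\neq v_i'$.

Given $\eps>0$, apply Proposition~\ref{prop:short} to the closed set $Q\times Y$. Let $\delta$ be the resulting constant, decreased so that $\exp(\fg_\delta)$ is open. Writing $Q^\circ$ and $C^\circ$ for the interiors, the set
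\[
 O=\{(y,y'):y\in Q^\circ,\ y'\in\exp(\fg_\delta)C^\circ y\}
\]
is open in $Y\times Y$. A pair in $O$ satisfies either $y'\in Cy$ or $S(y,y')\cap\fg_\delta\neq\varnothing$. Put $\nu_{n,k}=\int\eta^n_z\times\eta^k_z\,d\mu$. The family $\eta^n_z\times\eta^k_z$ is equivariant and the sequence is separated, so
\[
 \nu_{n,k}(O)\leq\eps\qquad\text{for each $n$ and all sufficiently large }k .
\]
For $f,f'\in C_c(Y)$, weak convergence in $L^2(\mu)$ gives
\[
 \lim_{n\to\infty}\lim_{k\to\infty}\int\eta^n_z(f)\eta^k_z(f')\,d\mu
 =\lim_{n\to\infty}\int\eta^n_z(f)\eta_z(f')\,d\mu=\int\eta_z(f)\eta_z(f')\,d\mu .
\]
So $\nu=\lim_n\lim_k\nu_{n,k}$ weakly, and $\nu(O)\leq\eps$ because $O$ is open. As $\eps$ is arbitrary, the set $\{y\in Q^\circ,\ y'\in C^\circ y\}$ is $\nu$-null. Letting $Q$ and $C$ exhaust $Y$ and $L$ gives \eqref{eq:diffuse}.
\end{proof}

\subsection{Hecke neighbours}

We now take $Z=Y=X$, with $L$ trivial. Let $\mu$ be any $a$-invariant probability measure on $X$, let $r\in\Comm_G(\Gamma)$ have degree $d$, and let
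\[
 \hat\mu=\int\frac1d\sum_{p_r(y)=x}\delta_y\,d\mu(x)
\]
be the uniform lift. Every lift $\lambda$ satisfies $\lambda(E)\leq\mu(p_r(E))\leq d\,\hat\mu(E)$, so $\lambda=\psi\hat\mu$ for a bounded $a$-invariant Borel function $\psi$. The next lemma recasts the Hopf argument of \cite[\S2.3]{AGC}.

\begin{lem}
\label{lem:hopf}
The measures $\eta_x=\frac1d\sum_{p_r(y)=x}\psi(y)\,\delta_{q_r(y)}$ form an equivariant family over $(X,\mu)$, and $J_\eta=(p_r,q_r)_*\lambda$.
\end{lem}

\begin{proof}
The formula for $J_\eta$ is immediate, and almost every $\eta_x$ has mass one because $\lambda$ projects to $\mu$. Choose $f_i\in C_c(X_r)$ converging to $\psi$ in $L^1(\hat\mu)$, and put
\[
 f_i^*(y)=\limsup_{T\to\infty}\frac1T\sum_{k=0}^{T-1}f_i(a^{-k}y).
\]
Each $f_i^*$ is $U^+$-invariant, since $a^{-1}$ contracts $U^+$ and $f_i$ is uniformly continuous. By the ergodic theorem and the invariance of $\psi$, we have $\|f_i^*-\psi\|_1\leq\|f_i-\psi\|_1\to0$. Taking an upper limit along a subsequence, we see that $\psi$ agrees almost everywhere with a $U^+$-invariant function. In the same way it agrees almost everywhere with a $U^-$-invariant function. A $\hat\mu$-null set has $\mu$-null image, so these agreements hold on the whole fibre over almost every $x$. The lemma follows because $p_r$ and $q_r$ commute with $G$.
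\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Suppose first that $\mu$ is $a$-ergodic, and let $\eta^n$ be the family attached to $\lambda_n$ by Lemma~\ref{lem:hopf}. For $x=g\Gamma$, the measure $\eta^n_x$ is supported on the finite set $g\Gamma r_n\Gamma/\Gamma$. For fixed $n$ and large $k$ we have $\deg r_k\neq\deg r_n$. The double cosets $\Gamma r_k\Gamma$ and $\Gamma r_n\Gamma$ are then distinct, so $\eta^n_x$ and $\eta^k_x$ have disjoint supports. Hence $(\eta^n)$ is separated, and Theorem~\ref{theo:separated} gives the result.

In general, let $\mu=\int\mu_\omega\,d\omega$ be the $a$-ergodic decomposition, and write $\lambda_n=\psi_n\hat\mu$ on $X_{r_n}$. Then $\lambda_n=\int\psi_n\hat\mu_\omega\,d\omega$. For almost every $\omega$, the measure $\psi_n\hat\mu_\omega$ is a lift of $\mu_\omega$ for all $n$. The theorem follows from the ergodic case by dominated convergence.
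\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hull}]
The map $(p_r,q_r)$ identifies $X_r$ with the $G$-orbit of $(\Gamma,r\Gamma)$ in $X\times X$. So the neighbours obtained from $r$ depend only on $\Gamma r\Gamma$.

By ergodicity of $\mu$, an $A$-invariant Borel subset of $X_r$ meets almost all fibres of $p_r$ in the same number of points. Its $\hat\mu$-measure is therefore a multiple of $1/d$. Thus $\hat\mu$ has at most $d$ ergodic components for $A$. Each of them is a lift of $\mu$. Every $A$-invariant lift is absolutely continuous with respect to $\hat\mu$, and so is a convex combination of these components.

List the images under $q_r$ of these components, over all double cosets, as $\nu_1,\nu_2,\ldots$. They are $A$-ergodic, and they have entropy $h_\mu(a)$ because finite-to-one factor maps preserve entropy. Only finitely many terms have degree below a given bound, so $\nu_i\to m_X$ by Theorem~\ref{theo:main}. The set in the statement is therefore a continuous affine image of the space of probability measures on the one-point compactification of $\mathbb N$. It is compact and convex, and it contains the convex hull of $\mathcal T(\mu)$ as a dense subset.
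\end{proof}

\section{Arithmetic applications}
\label{sec:applications}

\subsection{Equidistribution of translates}

\begin{proof}[Proof of Theorem~\ref{theo:translates}]
Suppose first that $\sigma$ is $a$-ergodic, and take $(Z,\mu)=(Y,\sigma)$. For $\ell\in L$, the family $\eta^\ell_z=\delta_{\ell z}$ is equivariant, with $\bar\eta^\ell=\ell_*\sigma$ and $J_{\eta^\ell}=(\mathrm{id},\ell)_*\sigma$. Tightness follows from Proposition~\ref{prop:tight}.

Let $\ell_n\to\infty$, and let $C\subset L$ be compact. The relation $\ell_kz\in C\ell_nz$ means that $\ell_k\in C\ell_n(\Lambda\cap L)$, which fails for fixed $n$ and large $k$. So the sequence $(\eta^{\ell_n})$ is separated, and Theorem~\ref{theo:separated} gives (1).

For (2), it suffices by Theorem~\ref{theo:separated} to check that $m_Y$ is the only $G$-invariant probability measure. Such a measure lifts to a Radon measure on $G\times L$ that is left $G$-invariant and right $\Lambda$-invariant. The lift is the product of a Haar measure on the unimodular group $G$ and a Radon measure on $L$ that is right invariant under the projection of $\Lambda$. As this projection is dense, the second factor is a Haar measure too.

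For general $\sigma$, let $\sigma=\int\sigma_\omega\,d\omega$ be the $a$-ergodic decomposition. Let $(Q_k)$ be an exhaustion of $Y$ by compact sets, and let $\ell_n\to\infty$, $g\in G$ and $f\in C_c(Y)$. By the ergodic case, the bounded quantities
\[
 \sup_{\ell\in L}(\ell_*\sigma_\omega)(Y\setminus Q_k)\qquad\text{and}\qquad\int\big(f(g\ell_ny)-f(\ell_ny)\big)\,d\sigma_\omega(y)
\]
tend to zero for almost every $\omega$, as $k\to\infty$ and $n\to\infty$ respectively. Dominated convergence gives (1), and it gives (2) in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:padic}]
Let $L=\PGL_2(\Q_p)$. Since $\diag(-1,1)\in\PGL_2(\Z[1/p])$, the group $G\times L$ acts transitively on $Y_p$. The stabiliser of the identity coset is a lattice that meets $L$ trivially, so $Y_p$ is admissible. The ergodic components of $\sigma$ project to those of $\pi_*\sigma$, so $\sigma$ has componentwise positive entropy. Now apply Theorem~\ref{theo:translates}(1), noting that $\pi$ sends every $G$-invariant probability measure to $m_X$.
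\end{proof}

\subsection{From Hecke neighbours to continued fraction patterns}

From now on $\Gamma=\SL_2(\Z)$, and we view $X$ as the space of unimodular lattices in $\R^2$. We need the following classical piece of the coding of the geodesic flow (compare \cite[Appendix~A]{EFS}).

\begin{lem}
\label{lem:coding}
For each pattern $w$ there is a non-empty open set $V_w\subset X$ with the following property. If $\beta$ is irrational and $\Omega_\beta$ meets $V_w$, then $w$ appears infinitely often in the expansion of $\beta$.
\end{lem}

\begin{proof}
Let $I_w\subset(0,1)$ be the open interval whose irrational points are those with partial quotients beginning with $w$. Let $V_w$ be the set of lattices that have a basis $(x_1,y_1),(x_2,y_2)$ with
\[
 1<y_1<y_2,\qquad x_1>0,\qquad-x_2/x_1\in I_w .
\]
This set is open and non-empty. Suppose that $a_tx_\beta\in V_w$. The basis vectors then have the form $(x_i,y_i)=(e^t(p_i-q_i\beta),e^{-t}q_i)$, with integers satisfying $p_1q_2-p_2q_1=\pm1$ and $q_2>q_1>e^t$. With $\vartheta=-x_1/x_2>1$ we obtain
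\[
 \beta=\frac{p_2\vartheta+p_1}{q_2\vartheta+q_1}.
\]
By \cite[Theorem~172]{HW}, this implies that $p_1/q_1$ and $p_2/q_2$ are consecutive convergents of $\beta$ and that $\vartheta$ is the next complete quotient. Since $1/\vartheta\in I_w$, the pattern $w$ follows a convergent whose denominator exceeds $e^t$. If $\Omega_\beta$ meets $V_w$, this happens for arbitrarily large $t$.
\end{proof}

\begin{lem}
\label{lem:transport}
Let $\alpha$ be irrational, let $\mu$ be an $A$-invariant probability measure on $\Omega_\alpha$, and let $r\in\Comm_G(\Gamma)$. Then $\mu$ has a lift $\lambda$ to $X_r$ such that $(q_r)_*\lambda$ is supported on $\Omega_\beta$, where $\beta=r^{-1}\cdot\alpha$.
\end{lem}

\begin{proof}
Let $\widetilde\Omega\subset X_r$ be the set of limit points of $a_tu^+(-\alpha)\Gamma_r$ as $t\to+\infty$. It is closed and $A$-invariant, and $p_r(\widetilde\Omega)=\Omega_\alpha$ because $p_r$ is proper. Define $\lambda$ by integrating the uniform probability measure on the finite set $p_r^{-1}(x)\cap\widetilde\Omega$ with respect to $\mu$. This is an $A$-invariant lift, and $(q_r)_*\lambda$ is supported on the limit set of $a_tu^+(-\alpha)r\Gamma$.

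The first row of $u^+(-\alpha)r$ is $(r_{11}-\alpha r_{21},\,r_{12}-\alpha r_{22})$, which is proportional to $(1,-\beta)$. Hence $u^+(-\alpha)ru^+(\beta)$ is lower triangular, say equal to $\pm a_{t_0}u^-(s)$. It follows that
\[
 a_tu^+(-\alpha)r\Gamma=u^-(e^{-2(t+t_0)}s)\,a_{t+t_0}x_\beta,
\]
so the limit set in question is $\Omega_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:patterns}]
Passing to an ergodic component, we obtain an $A$-ergodic probability measure $\mu$ on $\Omega_\alpha$ with positive entropy. Since $V_w$ is open and $m_X(V_w)>0$, Theorem~\ref{theo:main} gives $n_0$ such that $((q_r)_*\lambda)(V_w)>0$ whenever $\deg r\geq n_0$ and $\lambda$ is a lift of $\mu$ to $X_r$.

Let $M$ be an integer matrix with coprime entries and determinant $n\geq n_0$. Then $r=n^{1/2}M^{-1}$ has degree at least $n$. By Lemma~\ref{lem:transport} the set $\Omega_{M\cdot\alpha}$ meets $V_w$, and Lemma~\ref{lem:coding} applies. If $\det M\leq-n_0$, we use $\diag(-1,1)M$ instead, since the expansions of $\beta$ and $-\beta$ have a common tail. The statement about $n\alpha$ is the case $M=\diag(n,1)$.
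\end{proof}

\subsection{Lagrange constants and pseudo-absolute values}

\begin{proof}[Proof of Corollary~\ref{cor:littlewood}]
If $\alpha$ is not badly approximable, then $c(n\alpha)\leq n\,c(\alpha)=0$ for all $n$. Otherwise $h_{\rm cf}(\alpha)>0$. Fix an integer $m\geq1$. By Theorem~\ref{theo:patterns}, for all large $n$ infinitely many partial quotients of $n\alpha$ equal $m$, and so $c(n\alpha)\leq1/m$. Thus $c(n\alpha)\to0$.

The second assertion follows as in \cite[\S3]{BBEK}. For $q=e_kq'$ we have $q|q|_\cD\leq q'$, and hence
\[
 \liminf_{q\to\infty}q\,|q|_\cD\,\|q\alpha\|\leq\liminf_{q'\to\infty}q'\,\|q'e_k\alpha\|=c(e_k\alpha).
\]
The right side tends to zero as $k\to\infty$.
\end{proof}

\begin{thebibliography}{BBEK}

\bibitem[AGC]{AGC} M.~Aka and S.~Gonen Cohen, \emph{Equidistribution of Hecke neighbours and continued fraction patterns}, arXiv:2611.15558 (2026).

\bibitem[AV]{AV} A.~Avila and M.~Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. \textbf{181} (2010).

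\bibitem[BBEK]{BBEK} D.~Badziahin, Y.~Bugeaud, M.~Einsiedler and D.~Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. \textbf{151} (2015); arXiv:1405.5545.

\bibitem[BH]{BH} D.~Badziahin and S.~Harrap, \emph{Cantor-winning sets and their applications}, Adv. Math. \textbf{318} (2017); arXiv:1503.04738.

\bibitem[BQ]{BQ} Y.~Benoist and J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. (2) \textbf{174} (2011).

\bibitem[DM]{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16}, Amer. Math. Soc., 1993.

\bibitem[dMT]{dMT} B.~de Mathan and O.~Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. \textbf{143} (2004).

\bibitem[E]{E} M.~Einsiedler, \emph{Applications of measure rigidity of diagonal actions}, Proceedings of the International Congress of Mathematicians, Hyderabad, 2010.

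\bibitem[EFS]{EFS} M.~Einsiedler, L.~Fishman and U.~Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[EK]{EK} M.~Einsiedler and D.~Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. \textbf{143} (2007).

\bibitem[EL]{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. \textbf{10}, Amer. Math. Soc., 2010.

\bibitem[EO]{EO} A.~Eskin and H.~Oh, \emph{Ergodic theoretic proof of equidistribution of Hecke points}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem[HW]{HW} G.~H.~Hardy and E.~M.~Wright, \emph{An introduction to the theory of numbers}, 5th ed., Oxford University Press, 1979.

\bibitem[JR]{JR} A.~Johnson and D.~J.~Rudolph, \emph{Convergence under $\times_q$ of $\times_p$ invariant measures on the circle}, Adv. Math. \textbf{115} (1995).

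\bibitem[Li]{Li} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. (2) \textbf{163} (2006).

\bibitem[MT]{MT} G.~A.~Margulis and G.~M.~Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. \textbf{116} (1994).

\bibitem[MM]{MM} C.~Mauduit and C.~G.~Moreira, \emph{Generalized Hausdorff dimensions of sets of real numbers with zero entropy expansion}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem[MO]{MO} A.~Mohammadi and H.~Oh, \emph{Classification of joinings for Kleinian groups}, Duke Math. J. \textbf{165} (2016).

\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Rat]{Ra} M.~Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. (2) \textbf{118} (1983).

\end{thebibliography}

\end{document}
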